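\documentclass[12pt,oneside,reqno]{amsproc}
\usepackage{geometry,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Singular times]{Singular times of the Stefan problem in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular times of the one-phase Stefan problem form a set of Hausdorff dimension zero, in every space dimension. In particular the free boundary is smooth at almost every time.
\end{abstract}

\maketitle

\section{Introduction}
The one-phase Stefan problem describes ice melting in water. In terms of the time integral $u$ of the temperature it reads
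\begin{align}\label{eq:stefan}
\Delta u-u_t=\chi_{\{u>0\}},\qquad u\geq0,\qquad u_t\geq 0
\end{align}
in an open subset of $\R^n\times\R$, together with
\begin{align}\label{eq:warm}
u_t>0\quad\text{in}\ \cW:=\{u>0\}.
\end{align}
Here $\cW$ is the water, $\{u=0\}$ is the ice, and $\partial\cW$ is the free boundary. Singularities occur, for instance, when a piece of ice breaks or disappears. A basic question is how often this can happen.

By the work of Caffarelli \cite{C77} and Kinderlehrer--Nirenberg \cite{KN}, the free boundary is smooth outside a closed set $\Sigma$, at whose points $u$ is asymptotic to a quadratic polynomial. Uniqueness of this polynomial and the first structure results for $\Sigma$ are in \cite{Bl,LM}. The convergence can be slower than any power of the scale, even for a melting ball \cite{HV}. Figalli, Ros-Oton and Serra \cite{FRS} obtained expansions to all orders outside a subset of $\Sigma$ of parabolic dimension at most $n-2$. They deduced that the set of singular times has dimension zero if $n=2$, and at most $\frac12$ if $n=3$. Colombo \cite{Co} showed that it has measure zero if $n=4$. To our knowledge it has remained open whether the bound $\frac12$ can be lowered, and whether almost every time is regular when $n\geq5$. The second question is the parabolic counterpart of Schaeffer's conjecture for the obstacle problem, see \cite{FRS2}. We answer both.

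We now fix the notation. Put $\cH=\Delta-\partial_t$, and call $w$ subcaloric if $\cH w\geq0$. For $Y=(y,t_Y)$ let
\begin{align*}
Q_\sigma(Y)=B_\sigma(y)\times(t_Y-\sigma^2,t_Y+\sigma^2),\qquad
u_{Y,\sigma}(x,t)=\sigma^{-2}u(y+\sigma x,t_Y+\sigma^2t).
\end{align*}
The singular point under study is placed at the origin. For $t\leq0$ we write $r=\sqrt{-t}$ and $\rho=|x|+r$. Most of the work takes place in the regions
\begin{align}\label{eq:region}
\cP_\kappa=\big\{|x|\leq\kappa r|\log r|,\ 0<r\leq\kappa r_0\big\},\qquad 1\leq\kappa\leq3,
\end{align}
with $r_0$ small. In similarity variables they expand to the whole space.

The following known results will be used.

\begin{thm}\label{known}
Let $u$ solve \eqref{eq:stefan} and \eqref{eq:warm}.
\begin{enumerate}
\item[(a)] \cite{C77,CF} $D_x^2u$ is locally bounded, $u_t$ is continuous, and $\sup_{Q_\sigma(Y)}u\geq c(n)\sigma^2$ for $Y\in\overline\cW$.
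\item[(b)] \cite{C77,KN,CPS} There is $\epsilon_0(n)>0$ with the following property, for which \eqref{eq:warm} is not needed. If $|u-\frac12(x_n)_+^2|\leq\epsilon_0$ in $Q_1$, then $\cW=\{x_n>\phi(x_1,\dots,x_{n-1},t)\}$ in $Q_{1/2}$. There the derivatives of $\phi$, and those of $\sqrt{2u}$ on $\overline\cW$, are bounded in terms of $n$ and their order, and $\partial_n\sqrt{2u}\geq\frac12$ on $\overline\cW$.
\item[(c)] \cite{C77,Bl} If $0\in\Sigma$, then $u=p(x)+o(|x|^2+|t|)$, where $p=\frac12x\cdot Ax$, $A\geq0$ and $\operatorname{tr}A=1$.
\item[(d)] \cite{FRS} If moreover $p=\frac12x_n^2$, there is $\lambda>2$ such that $|u-p|\leq C\rho^\lambda$ for $t\leq0$. There is also a nonzero continuous function $q_0$ on $\{t<0\}$, the second blow-up, which has polynomial growth and is parabolically homogeneous of degree $\lambda$. It is supercaloric, caloric off $\{x_n=0\}$, and nonnegative on $\{x_n=0\}$.
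\end{enumerate}
\end{thm}

We call $u$ \emph{almost planar} at $(Y,\sigma)$ if a rotation of $u_{Y,\sigma}$ satisfies the hypothesis of (b). The \emph{rank} of a singular point is the rank of $A$. A set $E$ is \emph{flat in time} at $(x_0,t_0)$ if, for every $K$,
\begin{align}\label{eq:flat}
|t-t_0|=O(|x-x_0|^K)\quad\text{as}\ (x,t)\to(x_0,t_0)\ \text{in}\ E.
\end{align}

Our result is as follows.

\begin{thm}\label{main}
Let $n\geq2$ and let $u$ solve \eqref{eq:stefan} and \eqref{eq:warm}. Then $\Sigma$ is a countable union of sets, each of which is flat in time at all of its points. The set of singular times
\begin{align*}
\{t:\ (x,t)\in\Sigma\ \text{for some}\ x\}
\end{align*}
has Hausdorff dimension zero.
\end{thm}

One step of our proof adapts an argument of Gang and Wang \cite{GW} for mean curvature flow. They take a profile that is known on an expanding region in similarity variables, rescale so that the time left before the singularity is negligible, and let pseudolocality carry the profile to the singular time. Here Theorem \ref{known}(b) takes the place of pseudolocality. At points of rank one, the argument carries the two faces of a thin sheet of ice to the singular time, with all their derivatives. At points of higher rank we again prove regularity on an expanding region, and we use it to derive formal equations for $\Sigma$.

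Several other ingredients have precedents. The splitting of the water into two parts, at the rank one points outside an exceptional set, is due to \cite{FRS}. Semiconvexity estimates, cubic test functions and approximate solutions of the form $\frac12h_+^2$ also appear there. Linearizing at a non-explicit solution, in order to get past logarithmic scales, is an idea we take from Zaag's work on blow-up \cite{Z}. For related bounds on singular times of mean curvature flow, see \cite{CM,SWX}.

\section{Two preliminary lemmas}
Flatness in time will come from the following algebraic fact. We denote by $g^K$ the truncation of a formal series $g$ at degree $K$.

\begin{lem}\label{algebra}
Let $E\subset\R^m\times\R$, with coordinates $\xi=(x,t)$, and let $g$ be a finite family of series in $\R[[\xi]]$ without constant terms. Suppose that
\begin{enumerate}
\item[(i)] $g^K(\xi)=O(|\xi|^K)$ as $\xi\to0$ in $E$, for every $K$;
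\item[(ii)] every arc $\Gamma=(x(s),t(s))\in(s\,\C[[s]])^{m+1}$ with $g\circ\Gamma=0$ has $t(s)=0$.
\end{enumerate}
Then $E$ is flat in time at $0$.
\end{lem}

\begin{proof}
Suppose that no power of $t$ lies in the ideal $(g)\subset\C[[\xi]]$. Choose a prime ideal containing $(g)$ that is maximal among those not containing $t$. In the quotient every nonzero prime contains $t$, so the quotient has dimension one by Krull's principal ideal theorem. Its normalization is $\C[[s]]$, and this gives an arc contradicting (ii).

Hence $t^N\in(g)$ for some $N$. Truncating this relation and using (i), we get $|t|^N\leq C_K(|x|+|t|)^K$ on $E$ for all $K$, which implies \eqref{eq:flat}.
\end{proof}

\begin{lem}\label{concave}
Near a free boundary point there is a constant $M$ such that
\begin{align}\label{eq:semi}
|\nabla u|\leq Mu_t,\qquad D^2_{x,t}u\geq-Mu_t\,I.
\end{align}
For small $c>0$ the set $\{u=c\}$ is a graph $t=T_c(x)$ over a fixed ball, with $\nabla T_c=-\nabla u/u_t$ and $D^2T_c\leq C$. The constant $C$ is independent of $c$.
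\end{lem}

\begin{proof}
Let $Q$ be a small cylinder centred at the point. Let $0\leq w\leq1$ be continuous and subcaloric in $Q$, and zero on the ice. We claim that $w\leq Mu_t$ in $\frac14Q$, with $M$ independent of $w$.

The function $(w-Mu_t)_+$ is subcaloric. It vanishes outside $\{0<u_t<1/M\}$, whose measure tends to zero as $M\to\infty$, so it tends to zero uniformly in $\frac12Q$. So does $(u-Mu_t)_+$, by \eqref{eq:warm} and compactness. Hence $w+u-Mu_t\leq o(1)$ in $\frac12Q$. If this expression were positive at some $(x_1,t_1)\in\frac14Q$, then
\begin{align*}
w+u-Mu_t-\tfrac1{2n+1}\big(|x-x_1|^2+t_1-t\big)
\end{align*}
would violate the maximum principle in $\cW\cap\frac12Q\cap\{t\leq t_1\}$. This proves the claim.

Applying it to multiples of $|\partial_eu|$ gives the first inequality. In particular $\chi_\cW$ is monotone in an open cone of directions, so it has bounded variation.

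Let $D$ be a symmetric second difference quotient of $u$ in a space-time direction $\nu$. Its negative part is subcaloric and vanishes on the ice. We can write $D=\partial_\nu v$, where $v$ is an average of first difference quotients of $u$. Thus $v$ is bounded and $\cH v$ is bounded in $L^1$. By the weak $L^1$ Calder\'on--Zygmund estimate, $D$ is bounded in $L^{1/2}_{\rm loc}$, so the subsolution $D_-$ is locally bounded, uniformly in the step. The claim now gives the second inequality.

The statements about $T_c$ follow from the cone of monotonicity and from differentiating $u(x,T_c(x))=c$ twice.
\end{proof}

We also use the following \emph{localized maximum principle}. A nonnegative subcaloric function in $\{|x|\leq Lr,\ t\geq t_*\}$ is bounded by the sum of two terms. The first is the heat flow of its values at time $t_*$, extended by zero. The second is its supremum times the caloric measure of the lateral boundary. Seen from a point with $|x|\leq\vartheta Lr$, $\vartheta<1$, each dyadic range of $r$ on that boundary has caloric measure at most $Ce^{-cL^2}$, where $c=c(\vartheta)>0$. The same holds with $L=\kappa|\log r|$, and then $e^{-cL^2}$ is smaller than every power of $r$.

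\section{Extension of a thin sheet to the singular time}\label{sec:sheet}
This section treats the points of rank one. We write $x=(\bar x,x_n)$.

\begin{lem}\label{rankone}
The set of singular points of rank one is a countable union of sets that are flat in time at each of their points.
\end{lem}

The picture behind the lemma is that of a sheet of ice whose thickness vanishes at the singular time. As long as the sheet has no hole, its two faces move independently and stay smooth. Singular times are then critical values of the time at which the faces meet. So the first task is to keep holes away.

\begin{prop}\label{separate}
Let $0\in\Sigma$ and $p=\frac12x_n^2$. Near the origin and for $t\leq 0$, the ice lies in $\{|x_n|\leq C\rho^2\}$. There is a polynomial $\mu_\infty(\bar x,t)$, parabolically homogeneous of degree two, such that
\begin{align}\label{eq:ice}
u\big(\bar x,-\mu_\infty(\bar x,t),t\big)=0
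\end{align}
whenever $r$ is small and $|\bar x|\leq2r|\log r|$.
\end{prop}

\begin{proof}
Put $w=u-p$, so that $\cH w=-\chi_{\{u=0\}}$.

\emph{Step 1: cubic decay.} We exclude $2<\lambda<3$ in Theorem \ref{known}(d), adapting an argument of Franceschini and Savin \cite{FS}. Average the even part in $x_n$ of $q_0(\cdot,-1)$ against $e^{-|\bar x|^2/4}d\bar x$. The result $\bar q(x_n)$ solves Hermite's equation for $x_n>0$ and has polynomial growth. It is therefore a multiple of the Hermite function $H_\lambda(x_n/2)$.

We have $\bar q(0)\geq0\geq\bar q'(0^+)$. On the other hand, for $2<\lambda<3$ both
\begin{align*}
H_\lambda(0)=\frac{2^\lambda\sqrt\pi}{\Gamma(\frac{1-\lambda}2)}\quad\text{and}\quad
H_\lambda'(0)=-\frac{2^{\lambda+1}\sqrt\pi}{\Gamma(-\frac\lambda2)}
\end{align*}
are negative. Hence $\bar q=0$, and the nonpositive measure $\cH q_0$ vanishes. Then $q_0$ is a caloric polynomial, which is impossible for such $\lambda$.

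Thus $|w|\leq C\rho^3$. Since $u_t\geq0$ is subcaloric, it is controlled by its averages, and so $u_t\leq C\rho$. By \eqref{eq:semi} and the equation, $w_{ee}\geq-C\rho$ for unit $e\perp e_n$, and $w_{nn}\leq C\rho$. It follows that
\begin{align}\label{eq:lip}
|w|\leq C\rho^3,\qquad|\nabla w|\leq C\rho^2,\qquad|w_t|\leq C\rho.
\end{align}
On the ice $\partial_nw=-x_n$, which proves the first assertion.

\emph{Step 2: the profile.} Multiply $w$ by a fixed spatial cutoff. This causes only errors $O(e^{-c/r^2})$ in the Gaussian norms below, and we absorb them. Put
\begin{align*}
v(y,\tau)=r^{-3}w(ry,-r^2),\qquad f(\bar y,\tau)=v(\bar y,0,\tau)\geq0,\qquad r=e^{-\tau/2}.
\end{align*}
Then $v_\tau=\cL v+r^{-1}\chi$, where $\cL=\Delta-\frac12y\cdot\nabla+\frac32$. Here $0\leq\chi\leq1$ is supported in $|y_n|\leq Cr\langle\bar y\rangle^2$, with $\langle\bar y\rangle^2=1+|\bar y|^2$. Norms and inner products are taken with the weight $e^{-|y|^2/4}$, and $d\gamma=e^{-|\bar y|^2/4}d\bar y$.

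Let $\cL_D$ be $\cL$ with the Dirichlet condition on both sides of $\{y_n=0\}$. Its eigenvalues are $(3-k)/2$, $k\geq1$. Its kernel $\cE$ consists of the values at $t=-1$ of the functions
\begin{align*}
q=\mu(\bar x,t)\,x_n+P(\bar x,t)\,|x_n|+c_1x_n^3+c_2|x_n|^3
\end{align*}
that are caloric off $\{x_n=0\}$. Here $\mu$ and $P$ are arbitrary parabolically homogeneous polynomials of degree two, and they determine $c_1,c_2$. We identify $q$ with its values at $t=-1$. Since $\cL q=2P\delta_{\{y_n=0\}}$ and $|q|\leq C|y_n|\langle y\rangle^2$,
\begin{align}\label{eq:ode}
\frac d{d\tau}\langle v,q\rangle=2\int fP\,d\gamma+O(r).
\end{align}

Take $P=|\bar x|^2-t$. As $\|v\|$ is bounded, we obtain
\begin{align}\label{eq:finite}
\int^\infty\!\!\int f\langle\bar y\rangle^2\,d\gamma\,d\tau<\infty.
\end{align}
So the projection $\pi(\tau)$ of $v$ to $\cE$ has a limit $\pi_\infty$, and its odd part converges at the rate $O(r)$. Let $\mu_\infty$ and $P_\infty=at+\bar x\cdot B_\infty\bar x$ be the coefficients of $\pi_\infty$.

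By \eqref{eq:lip} and \eqref{eq:finite}, every limit of time translates of $v$ is a solution of $v_\tau=\cL_Dv$ that is bounded in norm for all $\tau\in\R$. Such a solution lies in $\cE$. Hence $v\to\pi_\infty$ locally uniformly. Since $w$ is supercaloric, $P_\infty\leq0$ for $t<0$, and therefore $B_\infty\leq0$. By \eqref{eq:semi}, $\partial_t\pi_\infty\geq|x_n|/M$, and therefore $a>0$.

\emph{Step 3: a barrier.} Let $L$ be large, $r_1=\sqrt{-t_1}\leq L^{-20}$ and $|\bar x_1|\leq2Lr_1$. Suppose that $q\in\cE$ has $\|q-\pi_\infty\|\leq1$ and $\mu=\mu_\infty$, and that
\begin{align}\label{eq:barrier}
P\leq\tfrac12at\ \ \text{for}\ |\bar x|\leq4Lr,\qquad
w\leq q+L^{-5}r_1^3\ \ \text{in}\ B_{3Lr_1}\times[2t_1,t_1].
\end{align}
We show that \eqref{eq:ice} holds at $(\bar x_1,t_1)$.

Put $s=x_n+\mu_\infty(\bar x_1,t_1)$ and $\sigma=r_1/L^2$. Consider the box $|\bar x-\bar x_1|\leq\sigma$, $|s|\leq\sigma$, $0\leq t_1-t\leq\sigma^2$. In it $\mu_\infty$ varies by $O(r_1^2/L)$, so
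\begin{align*}
u\leq\tfrac12s^2-\tfrac a4r_1^2|s|+2L^{-5}r_1^3.
\end{align*}
On the parabolic boundary of the box, the right side is at most
\begin{align*}
\varphi=\tfrac12s^2+\frac{ar_1^2}{8n\sigma}\big(|\bar x-\bar x_1|^2+t_1-t-ns^2\big).
\end{align*}
Since $\varphi\geq0$ and $\cH\varphi\leq1$, comparison gives $u\leq\varphi$ in the box. This proves \eqref{eq:ice} at $(\bar x_1,t_1)$.

\emph{Step 4: doubling the region.} Call $(L,\tau_1)$ \emph{good} if $\tau_1\geq100\log L$ and \eqref{eq:ice} holds for $|\bar x|\leq Lr$ and $\tau\geq\tau_1$. For a fixed large $L$, Step 3 with $q=\pi_\infty$ shows that $(L,\tau_1)$ is good for all large $\tau_1$. We claim that if $(L,\tau_1)$ is good and both entries are large, then $(2L,\tau_1+100\log L)$ is good.

By \eqref{eq:lip}, for $\tau\geq\tau_1$ we have
\begin{align}\label{eq:f}
f\leq Cr\langle\bar y\rangle^4\ \ \text{for}\ |\bar y|\leq L,\qquad f\leq C\langle\bar y\rangle^3\ \ \text{everywhere}.
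\end{align}
Let $B(\tau)$ be the matrix of $\pi(\tau)$ that corresponds to $B_\infty$. For a unit vector $e\perp e_n$, use \eqref{eq:ode} with $q=|y_n|((e\cdot\bar y)^2-2)$. Then $\langle v,q\rangle$ is a positive multiple of $e\cdot Be$, and $P\geq-2$. Integrating to infinity gives
\begin{align*}
e\cdot B(\tau)e\leq Cr+C\int_\tau^\infty\!\!\int f\,d\gamma
\leq Cr+\frac C{L^2}\int_\tau^\infty\!\!\int f|\bar y|^2d\gamma\leq\frac a{100L^2},
\end{align*}
by \eqref{eq:finite} and \eqref{eq:f}. So $\pi(\tau)$ satisfies the first condition in \eqref{eq:barrier}.

Next, $v(\tau+1)-e^{\cL_D}v(\tau)$ is the sum of the Poisson integral of $f$ and the Dirichlet potential of $r^{-1}\chi$. The former has norm $O(r+e^{-cL^2})$ by \eqref{eq:f}. The latter has norm $O(r)$, because $\int r^{-1}\chi|y_n|\,dy_n\leq Cr\langle\bar y\rangle^4$. Sum the decaying modes from $\tau_1$ and the growing modes from infinity. This gives
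\begin{align}\label{eq:nonneutral}
\|v(\tau)-\pi(\tau)\|\leq C\big(e^{-(\tau-\tau_1)/2}+e^{-\tau_1/2}+e^{-cL^2}\big).
\end{align}

Now let $t_1$ correspond to a rescaled time at least $\tau_1+100\log L$, and put $t_*=L^2t_1$. Let $q$ be the projection $\pi$ at time $t_*$, with its odd part replaced by that of $\pi_\infty$. By \eqref{eq:nonneutral}, $\|v-q\|\leq L^{-40}$ at that time.

In $\{|x|\leq4Lr,\ t_*\leq t\leq t_1\}$ the function $w-q$ is subcaloric off the ice, because $P\leq0$ there. On the ice it is at most $CL^8r_1^4$. Apply the localized maximum principle to $(w-q-CL^8r_1^4)_+$. In $B_{3Lr_1}\times[2t_1,t_1]$ it gives
\begin{align*}
w-q\leq Cr_1^3\big(L^{-37}+L^8r_1+L^6e^{-cL^2}\log L\big)\leq L^{-5}r_1^3.
\end{align*}
Step 3 now proves the claim.

After $k$ iterations $L$ has been multiplied by $2^k$, while $\tau_1$ has increased by $O(k^2)$. So \eqref{eq:ice} holds for $|\bar x|\leq re^{c\sqrt\tau}$ when $\tau$ is large, which is more than we need.
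\end{proof}

\begin{proof}[Proof of Lemma \ref{rankone}]
Place a point of rank one at the origin. The graph in \eqref{eq:ice} cuts $\cP_1$ into two parts. Let $u_\pm$ be $u$ multiplied by their indicator functions. Both $u$ and $\nabla u$ vanish on the graph, so $u_+$ and $u_-$ each solve \eqref{eq:stefan}.

For a small number $\sigma$ put $R=\sigma|\log\sigma|$. If $R\leq r_0$, then for some unit vector $e$
\begin{align}\label{eq:class}
\big|u_\pm-\tfrac12(\pm x\cdot e)_+^2\big|\leq\epsilon_0R^2\quad\text{in}\ B_R\times[-R^2,-\sigma^2].
\end{align}
We may take $e$ from a fixed countable dense set and $1/r_0$ an integer. Let $E$ be the set of rank one points for which a given pair $(e,r_0)$ works. There are countably many such sets. We assume $e=e_n$ and $0\in E$, and prove that $E$ is flat in time at $0$.

We extend each face to the singular time, in the manner of \cite{GW}. Let $u^\sigma$ solve the obstacle problem in $Q_R$, with $u^\sigma=u_+$ for $t\leq-\sigma^2$ and with lateral values held constant after that time. By comparison, $u^\sigma$ is nondecreasing in time and satisfies \eqref{eq:class} in all of $Q_R$. By Theorem \ref{known}(b), its free boundary in $Q_{R/2}$ is the graph of a function $\phi^\sigma$ whose derivatives are bounded by powers of $1/R$.

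At the scale $R$, the time left until the singularity is only $|\log\sigma|^{-2}$. The function $|u^\sigma-u^{\sigma/2}|$ is subcaloric and vanishes for $t\leq-\sigma^2$. It is therefore at most $Ce^{-c|\log\sigma|^2}$ in $B_{R/4}\times[-64\sigma^2,64\sigma^2]$. Since $u^\sigma\geq\frac18(x_n-\phi^\sigma)_+^2$, and likewise for $u^{\sigma/2}$, a bound of the same form holds for $\phi^\sigma-\phi^{\sigma/2}$. By interpolation it holds for each derivative of this difference on $\{|\bar x|\leq4\sigma,\ |t|\leq16\sigma^2\}$.

Now sum over dyadic $\sigma$. For $t\leq-\sigma^2$ the function $\phi^\sigma$ is the upper face $\phi_+$ of the ice. Hence all derivatives of $\phi_+$ are bounded on the paraboloid $\{|\bar x|^2\leq-t\}$ near its vertex. The same holds for the lower face $\phi_-$, and at every point of $E$, with constants that are uniform on $E$.

Thus the thickness $d=\phi_+-\phi_-$ has a Taylor series at each point of $E$. There $d=0$ and $\nabla_{\bar x}d=0$, by the first assertion of Proposition \ref{separate}. Also $d_t\leq-2/M$ by \eqref{eq:semi}.

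Let $\hat d$ be the Taylor series at $0$. If $X\in E$ is at parabolic distance $\ell$ from $0$, the paraboloids with vertices $0$ and $X$ have a common point at parabolic distance $O(\ell)$. We apply Taylor's formula from that point in each of these convex sets. It shows that $g=(\hat d,\nabla_{\bar x}\hat d)$ satisfies Lemma \ref{algebra}(i) on the projection of $E$ to the variables $(\bar x,t)$.

If $g\circ\Gamma=0$, then differentiating $\hat d\circ\Gamma=0$ gives $\hat d_t(\Gamma)\,t'(s)=0$. As $\hat d_t(0)\neq0$, condition (ii) holds as well. Lemma \ref{algebra} completes the proof.
\end{proof}

\section{Regularity in an expanding region}\label{sec:region}
In this section and the next, the origin is a singular point of rank at least two, and $p=\frac12x\cdot Ax$ is its polynomial. We show that the free boundary in $\cP_3$ is regular at almost the parabolic scale.

\begin{lem}\label{regular}
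Let $\delta>0$, and let $Y\in\overline\cW\cap\cP_3$ with $r=\sqrt{-t_Y}$ sufficiently small. Then either $u(Y)\geq r^{2+2\delta}$, or $u$ is almost planar at $(Y,\sigma)$ for some $\sigma\geq r^{1+\delta}$.
\end{lem}

The reason is that the ice is close to $\ker A$, a plane of codimension at least two, and bounded caloric functions do not see such a plane. The first derivatives of $u$ therefore behave like caloric functions on the whole space. This leaves no room for a second, nearly singular point in $\cP_3$.

We first restate the conclusion. Given $\epsilon>0$, choose $\sigma_0$ such that $|u_{0,\sigma}-p|\leq\epsilon/2$ in $Q_{1/\epsilon}$ for all $\sigma\leq\sigma_0$. For $Y$ near $0$, let $\varrho_\epsilon(Y)$ be the least $\varrho\geq0$ such that
\begin{align*}
\|u_{Y,\sigma}-p\|_{L^\infty(Q_{1/\epsilon})}<\epsilon\quad\text{for all}\ \sigma\in(\varrho,\sigma_0].
\end{align*}
Then $\varrho_\epsilon(Y)\to0$ as $Y\to0$.

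\begin{lem}\label{exit}
There is $c=c(\epsilon,u)>0$ with the following property. Let $Y\in\overline\cW\cap Q_c$, and suppose that $\varrho=\varrho_\epsilon(Y)>0$ and $u(Y)\leq c\varrho^2$. Then $u$ is almost planar at $(Y,\sigma)$ for some $\sigma\in[c\varrho,\varrho]$. In particular $\varrho_\epsilon=0$ on $\Sigma\cap Q_c$.
\end{lem}

\begin{proof}
Take counterexamples $Y_j,\varrho_j$ with $c=1/j$. By Theorem \ref{known}(a), a subsequence of $u_{Y_j,\varrho_j}$ converges to an entire time-independent solution $u_\infty\neq p$, with $0$ on its free boundary. Such a solution is convex, and it is either a quadratic polynomial or has only regular free boundary points \cite{C98}. The second case contradicts the choice of $Y_j$. So $u_\infty=\frac12x\cdot A'x$ with $A'\geq0$ and $\operatorname{tr}A'=1$.

We now follow Caffarelli's proof of uniqueness of blow-ups. For a unit vector $e$, the functions $h_\pm=(\pm\partial_eu-|\nabla u(Y_j)|)_+$ are subcaloric, satisfy $h_+h_-=0$, and vanish at $Y_j$. Let $G_j$ be the backward heat kernel at $Y_j$, let $\zeta$ be a fixed cutoff, and put
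\begin{align*}
\Phi_j(\sigma)=\sigma^{-4}\prod_\pm\int_{t_{Y_j}-\sigma^2}^{t_{Y_j}}\int|\nabla(\zeta h_\pm)|^2G_j.
\end{align*}
The monotonicity formula of \cite{C93}, see also \cite[Chapter 12]{CS}, states that $\Phi_j(\sigma')\leq\Phi_j(\sigma)+Ce^{-c/\sigma^2}$ for $\sigma'\leq\sigma$.

Take $\sigma'=\varrho_j$, let $j\to\infty$, and then let $\sigma\to0$. We get $|A'e|\leq|Ae|$ for all $e$. Hence $A'^2\leq A^2$, and so $A'\leq A$. The traces agree, so $A'=A$, a contradiction.
\end{proof}

In view of Lemma \ref{exit}, Lemma \ref{regular} follows from the next statement, applied with a smaller $\delta$.

\begin{prop}\label{scale}
For each $\delta\in(0,\frac1{10})$ there is $\epsilon>0$ such that $\varrho_\epsilon(Y)\geq r^{1+\delta}$ for all $Y\in\cP_3$ with $r=\sqrt{-t_Y}$ sufficiently small.
\end{prop}

The proof uses a three-scale inequality of the kind introduced by Simon \cite{Si}. From now on the scales $\sigma$ are powers of $\frac12$. Put
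\begin{align*}
N_Y(w,\sigma)^2=\int_{|z|\leq|\log\sigma|}w(y+\sigma z,t_Y-\sigma^2)^2e^{-|z|^2/4}dz,
\end{align*}
and omit $Y$ when $Y=0$. We say that $w$ is \emph{$\epsilon$-caloric} at $(Y,\sigma)$ if $\sigma\leq\epsilon$, $N:=N_Y(w,\sigma)>0$, and the following hold on the part of $Y+\cP_1$ where $\sigma/4\leq\sqrt{t_Y-t}\leq\sigma$:
\begin{align*}
&|w|\leq e^{|\log\sigma|^{3/2}}N,\qquad \sigma^2\cH(|w|-\epsilon N)_+\geq-\epsilon N,\\
&\sigma^2|\cH w|\leq\epsilon N\quad\text{where}\ |x-y|<\sigma/\epsilon\ \text{and}\ p(x-y)>2\epsilon\sigma^2.
\end{align*}

\begin{lem}\label{three}
For each noninteger $\lambda>0$ there is $\epsilon(\lambda)>0$ with the following property. If $w$ is $\epsilon(\lambda)$-caloric at $(Y,\sigma)$ and
\begin{align}\label{eq:ratio}
N_Y(w,\sigma/2)\geq2^{-\lambda}N_Y(w,\sigma),
\end{align}
then \eqref{eq:ratio} also holds with $\sigma/2$ in place of $\sigma$.
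\end{lem}

\begin{proof}
Let $w_j$ be $\epsilon_j$-caloric with $\epsilon_j\to0$. Translate and rescale so that $Y=0$, $\sigma=1$ and $N=1$. By the localized maximum principle, $|w_j|$ is bounded by the heat flow of $|w_j(\cdot,-1)|$, up to an error that tends to zero both locally and in the Gaussian norm. By Mehler's formula, for $t>-1$ the functions $w_j$ are then locally bounded, and their squares are uniformly integrable against the Gaussian.

A subsequence thus converges locally uniformly off $\ker A$, and in the Gaussian norm at each time in $(-1,-\frac1{16}]$. The limit is locally bounded and caloric off a plane of codimension at least two, so it is caloric. By its Hermite expansion, its squared norm at scale $s$ is $\sum_kc_k^2s^{2k}$, where $\sum_k c_k^2\leq1$.

If the $w_j$ were counterexamples, the limit would be nonzero and would satisfy
\begin{align*}
\sum_kc_k^2\,4^{-k}\big(4^{k-\lambda}+4^{\lambda-k}-2\big)\leq0.
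\end{align*}
This is impossible, since $\lambda$ is not an integer.
\end{proof}

In our applications $w$ is bounded by a power of $1/\sigma$, and the errors in the definition decay at least like $\sigma^\lambda$. Inequality \eqref{eq:ratio} then keeps $w$ $\epsilon$-caloric at the next scale. So the lemma can be iterated for as long as the ice stays close to $\ker A$.

Let $\cU$ be the space of functions $U$ with the following properties, for some $\kappa>1$. They are continuous on $\overline\cW\cap\cP_\kappa$, caloric in the water, and bounded by a power of $1/r$. On the free boundary they are $O(r^{2-\eta})$ for every $\eta>0$. We extend them by zero to the rest of the ice. Examples are $u_t$ and $\partial_eu$.

Call $U\in\cU$ \emph{small} if $N(U,\sigma)=O(\sigma^{2-\eta})$ for every $\eta>0$. The localized maximum principle gives, for $\sigma\in[2\rho,4\rho]$,
\begin{align}\label{eq:point}
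|U(x,t)|\leq CN(U,\sigma)+C_\eta\rho^{2-\eta}\quad\text{in}\ \cP_{\kappa'},\ \kappa'<\kappa.
\end{align}
For $U=\partial_eu$ this holds at all points near $0$ with $t\leq0$.

\begin{lem}\label{affine}
Let $\mathcal V\subset\cU$ be a finite-dimensional space with no nonzero small element. If $U_j\in\mathcal V\setminus\{0\}$ and $\sigma_j\to0$, then a subsequence of $U_j(\sigma_jx,\sigma_j^2t)/N(U_j,\sigma_j)$ converges on $\{t<0\}$, in the sense above, to a nonzero affine function of $x$. Consequently $\dim\mathcal V\leq n+1$, and uniformly on $\mathcal V$,
\begin{align}\label{eq:lower}
N(U,\sigma/2)\geq(\tfrac12-o(1))N(U,\sigma),\qquad N(U,\sigma)\geq\sigma^{1+o(1)}\|U\|.
\end{align}
\end{lem}

\begin{proof}
First fix $U\neq0$. For some $\lambda\in(1,2)$ the sequence $\sigma^{-\lambda}N(U,\sigma)$ is unbounded. Consider a scale $\sigma/2$ at which it exceeds all its earlier values. Then \eqref{eq:ratio} holds. Also $N(U,\sigma)\geq\sigma^\lambda$ if $\sigma$ is small, because the localized maximum principle gives $N(U,\sigma/2)\leq N(U,\sigma)+o(\sigma^\lambda)$. So Lemma \ref{three} applies, and \eqref{eq:ratio} holds at all smaller scales.

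The normalized limits are therefore caloric on $\{t<0\}$, with norm $O(s^\lambda)$ at large scales $s$. Hence they are affine, and \eqref{eq:lower} holds for $U$.

At a sufficiently small scale, the hypotheses of Lemma \ref{three} with $\lambda=\frac32$ now hold on a neighbourhood of $U$ in $\mathcal V$. By compactness of the unit sphere, they hold on all of $\mathcal V\setminus\{0\}$ below a fixed scale. This proves the convergence for sequences $U_j$, and with it \eqref{eq:lower}. Finally, bases that are orthonormal for $N(\cdot,\sigma_j)$ subconverge to orthonormal affine functions, which bounds the dimension.
\end{proof}

By \eqref{eq:semi}, $u_t$ is not small. Its limits are nonnegative and affine, hence constant. Therefore
\begin{align}\label{eq:temp}
N(u_t,\sigma/2)=(1+o(1))N(u_t,\sigma),\qquad N(u_t,\sigma)=\sigma^{o(1)}.
\end{align}

\begin{proof}[Proof of Proposition \ref{scale}]
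Let $V$ be the space of vectors $e$ for which $\partial_eu$ is small, and write $y=y_V+y^\perp$ accordingly. Let $R$ be small and let $z\in V$ satisfy $|z|\leq R|\log R|^2$. We integrate \eqref{eq:point} along $V$, and then interpolate with the bound on $D_x^2u$. For $t\leq0$ and $\rho\leq R|\log R|^2$ this gives
\begin{align}\label{eq:shift}
|u(x+z,t)-u(x,t)|\leq R^{2.9},\qquad|\nabla u(x+z,t)-\nabla u(x,t)|\leq R^{1.4}.
\end{align}

Put $\lambda=\delta/10$ and $\epsilon=\epsilon(\lambda)$. Suppose that $\varrho_\epsilon(Y)<r^{1+\delta}$ along a sequence $Y\to0$ in $\cP_3$, and choose $\sigma\in[r^{1+\delta},2r^{1+\delta}]$. Then $u(Y)\leq\epsilon\sigma^2$, so
\begin{align}\label{eq:grad}
|\nabla u(x,t)|\leq C(\sigma+|x-y|)\quad\text{for}\ |t-t_Y|\leq\sigma^2.
\end{align}

We first show that
\begin{align}\label{eq:away}
|y^\perp|\geq cr.
\end{align}
By \eqref{eq:temp} and continuity, $u_t$ satisfies \eqref{eq:ratio} at $Y$ at some fixed small scale. Lemma \ref{three} gives $N_Y(u_t,\sigma)\geq c\sigma^\lambda$. So $u_t(z,t_Y-\sigma^2)\geq c\sigma^\lambda$ for some $z$ with $|z-y|\leq\sigma|\log\sigma|$. Since $u_{tt}\geq-C$, the point $Z=(z,t_Y)$ satisfies
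\begin{align*}
u_t(Z)\geq c\sigma^\lambda,\qquad b:=u(Z)\geq c\sigma^{2+\lambda}\geq r^{5/2}.
\end{align*}

By \eqref{eq:grad}, $|\nabla T_b(z)|\leq C\sigma^{1-\lambda}|\log\sigma|=o(r)$. By \eqref{eq:shift} with $R=r$, we have $u(y_V,0)<b$, that is, $T_b(y_V)>0$. Lemma \ref{concave} now gives
\begin{align*}
0<-r^2+o(r)\,|y_V-z|+C|y_V-z|^2.
\end{align*}
As $|y_V-z|\leq|y^\perp|+o(r)$, this proves \eqref{eq:away}.

Let $R$ be a dyadic scale comparable to $|y^\perp|$, and apply Lemma \ref{affine} at this scale to $\mathcal V=\{\partial_eu:e\in V^\perp\}$. Along a subsequence, the limits form a space of affine functions of dimension $\dim V^\perp$. They are invariant under translation along $V$, by \eqref{eq:lower} and \eqref{eq:shift}.

These limits have no constant term. Otherwise some $\partial_eu$ would satisfy \eqref{eq:ratio} with exponent $\frac12$ at one small scale, hence at all smaller scales, contradicting $|\nabla u|\leq C\rho$. So the limits are exactly the linear functions of $x^\perp$.

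We can therefore choose unit vectors $e\in V^\perp$ along the sequence so that the limit of the normalized $\partial_eu$ does not vanish at $\lim y^\perp/R$. By \eqref{eq:shift}, translation by $y_V$ does not change this limit. By \eqref{eq:point} and \eqref{eq:lower}, the normalized functions are bounded by $C(1+\rho/R)^{3/2}$ in the range considered, so their Gaussian norms centred at $Y$ converge as well.

Near $Y$ the constant term of the limit dominates. Hence $\partial_eu$ satisfies \eqref{eq:ratio}, with exponent $\lambda$, at $Y$ and at a scale that is a fixed small multiple of $R$. Iterating Lemma \ref{three} down to $\sigma$, we obtain
\begin{align*}
N_Y(\partial_eu,\sigma)\geq cR^{1+\lambda}\sigma^\lambda\geq cr^{1+3\lambda}.
\end{align*}
But \eqref{eq:grad} bounds the left side by $Cr^{1+\delta}$. This is a contradiction.
\end{proof}

\section{Formal equations for the singular set}\label{sec:formal}
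We can now treat the points of higher rank.

\begin{lem}\label{ranktwo}
The set $\Sigma$ is flat in time at every singular point of rank at least two.
\end{lem}

The idea is a formal Lyapunov--Schmidt reduction. We regard the translate $u(\xi+\cdot)$, $\xi\in\R^{n+1}$, as a perturbation of $u$ itself. By Lemma \ref{affine}, at most $n+1$ modes of the perturbation decay more slowly than $u$ by a power of the scale. Removing them order by order in $\xi$ defines formal series $g(\xi)$, and these must vanish when $\xi$ is singular.

We say that a smooth function $F$ on $\overline\cW\cap\cP_\kappa$ belongs to $\cS^m$ if
\begin{align*}
|\partial_x^\alpha\partial_t^kF|\leq C_{\alpha,k,\eta}\,r^{m-|\alpha|-2k-\eta}\quad\text{for all}\ \alpha,\ k\ \text{and}\ \eta>0.
\end{align*}
Put $\cS=\bigcup_m\cS^m$ and $h=\sqrt{2u}$. By Lemma \ref{regular}, we can apply Theorem \ref{known}(b) and Schauder estimates on cylinders of size $cr^{1+\delta}$. Since $\delta$ is arbitrary, the following hold after an arbitrarily small decrease of $\kappa$.
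\begin{enumerate}
\item[(S1)] $h\in\cS^1$.
\item[(S2)] If $F\in\cS^m$ vanishes on the free boundary, then $F/h\in\cS^{m-1}$.
\item[(S3)] Suppose that $U$ is caloric in the water, is $O(r^{m-\eta})$ for all $\eta>0$, and agrees on the free boundary with a function in $\cS^m$. Then $U\in\cS^m$.
\end{enumerate}
In the inductions below we choose the successive decreases so that $\kappa$ stays above $2$.

\begin{lem}\label{modes}
There are $J_0,\dots,J_n\in\cU\cap\cS$ that vanish on the free boundary and form a basis of $\cU$ modulo small functions.
\end{lem}

\begin{proof}
For a small scale $\sigma_*$, solve the heat equation in $\cW\cap\cP_3\cap\{r<\sigma_*\}$ with initial values $1,x_1/\sigma_*,\dots,x_n/\sigma_*$, and with zero values on the rest of the parabolic boundary.

After rescaling by $\sigma_*$, these solutions are bounded by $C(1+|x|)$. As $\sigma_*\to0$ they converge to $1,x_1,\dots,x_n$, because $\ker A$ is removable. So for a fixed small $\sigma_*$, every nontrivial combination satisfies the hypotheses of Lemma \ref{three} with $\lambda=\frac32$ at the scale $\sigma_*/2$. No such combination is small.

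These functions span the quotient by the dimension bound in Lemma \ref{affine}. After decreasing $r_0$, they lie in $\cS$ by (S3).
\end{proof}

\begin{prop}\label{family}
There are formal series $\hat h(\xi,c)$ in $(\xi,c)\in\R^{n+1}\times\R^{n+1}$, with coefficients in $\cS$, and $g(\xi)\in\R[[\xi]]^{n+1}$, with $g(0)=0$, such that
\begin{enumerate}
\item[(i)] $\cH(\frac12\hat h^2)=1$ in the water;
\item[(ii)] $\hat h(\xi,0)$ is the Taylor series of $h(\xi+\cdot)$, and $\partial_{c_i}\hat h(0,0)=J_i/h$;
\item[(iii)] all coefficients of $\hat h(\xi,g(\xi))$ lie in $\cS^1$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\alpha\neq0$, the coefficient of index $\alpha$ in $\frac12\hat h^2$ is $U_\alpha=h\hat h_\alpha+b_\alpha$, where $b_\alpha$ is a sum of products of two coefficients of lower degree. Condition (i) says that each $U_\alpha$ is caloric. This holds for the coefficients prescribed by (ii).

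We define the others by induction on the degree. Let $U_\alpha$ solve the heat equation in $\cW\cap\cP_\kappa$ with the values $b_\alpha$ on the parabolic boundary. By the maximum principle it is bounded by a power of $1/r$, so it lies in $\cS$ by (S3). Put $\hat h_\alpha=(U_\alpha-b_\alpha)/h$, which lies in $\cS$ by (S2).

Now suppose that $g$ has been chosen in degrees below $k$, and that the coefficients $h_\alpha$ of $\hat h(\xi,g(\xi))$ lie in $\cS^1$ for $|\alpha|<k$. Let $|\alpha|=k$. The coefficient of $\xi^\alpha$ in $\frac12\hat h(\xi,g(\xi))^2$ is caloric, lies in $\cS$, and equals $hh_\alpha$ plus a function in $\cS^2$. It therefore belongs to $\cU$.

Adding $g_\alpha\xi^\alpha$ to $g$ changes this coefficient by $\sum_ig_{\alpha,i}J_i$, and changes no other coefficient of degree at most $k$. By Lemma \ref{modes} we can choose $g_\alpha$ to make it small. It then lies in $\cS^2$, by \eqref{eq:point} and (S3). Hence $h_\alpha\in\cS^1$ by (S2).
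\end{proof}

\begin{proof}[Proof of Lemma \ref{ranktwo}]
We verify the two hypotheses of Lemma \ref{algebra} for $g$ and $E=\Sigma$.

\emph{Step 1: formal arcs.} Let $\Gamma=(x(s),t(s))$ satisfy $g\circ\Gamma=0$. By Proposition \ref{family}(ii) and (iii), the formal expansion $u(\Gamma(s)+\cdot)=\sum_ks^ku_k$ in the water has all its coefficients in the complexification of $\cS^2$. The chain rule gives
\begin{align*}
\sum_kks^{k-1}u_k=x'(s)\cdot\sum_ks^k\nabla u_k+t'(s)\sum_ks^k\partial_tu_k.
\end{align*}
Suppose that $t'\neq0$, and compare the coefficients of the lowest power of $s$ occurring in $t'$. We get $u_t\in\cS^1$, which contradicts \eqref{eq:temp}. So $t(s)=0$.

\emph{Step 2: an approximate solution.} Fix $K\geq1$. Suppose, for a contradiction, that
\begin{align}\label{eq:large}
|g^K(\xi)|\geq|\xi|^K
\end{align}
along a sequence $\xi\to0$ in $\Sigma\setminus\{0\}$. We work in the part of $\cP_1$ where $|\xi|^{5K}\leq r\leq|\xi|^\nu$. The constant $\nu>0$ will be small, depending on $K$.

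Only finitely many coefficients of $\hat h$, and finitely many of their derivatives, will be used. Extend these coefficients smoothly into a collar of the ice of width $cr^{1+\delta}$, using the graphs of Theorem \ref{known}(b) and a partition of unity. We can arrange that $h\leq-\frac14\operatorname{dist}(\cdot,\cW)$ in the collar, where the distance is taken at fixed time. Identities that hold in the water hold to infinite order at its boundary.

The extensions obey the bounds defining $\cS^m$ up to a factor $r^{-C_K\delta}$. We fix $\delta$ so small that this factor is at most $|\xi|^{-1/(4K+4)}$ in our range of $r$.

Let $h^\xi$ be the truncation of $\hat h(\xi,g(\xi))$ at degree $K$. Put $U^\xi=\frac12(h^\xi)_+^2$ in the water and the collar, and $U^\xi=0$ elsewhere. By Proposition \ref{family}(iii),
\begin{align*}
|h^\xi-h|\leq C|\xi|^{1-\frac1{4K+4}}r.
\end{align*}
So $\{h^\xi>0\}$ reaches only a comparable distance into the ice, far less than the width of the collar. In particular $U^\xi$ is $C^{1,1}$.

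In $\cH(\frac12(h^\xi)^2)-1$, the terms of degree at most $K$ in $\xi$ vanish in the water. In the collar we estimate them by Taylor's formula to order $K+1$. The remaining terms have coefficients in $\cS^0$. This gives
\begin{align*}
\cH U^\xi=\chi_{\{U^\xi>0\}}\big(1+O(|\xi|^{K+1/2})\big).
\end{align*}

Put $w=U^\xi-u(\xi+\cdot)$. Where $w>0$ we have $U^\xi>0$, and where $w<0$ we have $u(\xi+\cdot)>0$. Hence
\begin{align}\label{eq:w}
\cH|w|\geq-C|\xi|^{K+1/2},\qquad|w|\leq Cr^2|\log r|^2.
\end{align}
Moreover $|\cH w|\leq C|\xi|^{K+1/2}$ wherever both functions are positive.

Let $\epsilon=\epsilon(\frac32)$. Since $\xi$ is singular, Lemma \ref{exit} gives $\varrho_\epsilon(\xi)=0$. So both functions are positive on the set that appears in the definition of $\epsilon$-caloric. It follows that $w$ is $\epsilon$-caloric at $(0,\sigma)$, for each $\sigma\in[|\xi|^{4K},|\xi|^\nu]$ such that
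\begin{align}\label{eq:persist}
N(w,\sigma)\geq|\xi|^K\sigma^{3/2}.
\end{align}

\emph{Step 3: the contradiction.} Let $\sigma_1$ be the largest dyadic scale below $|\xi|^\nu$, and consider $\sigma_1/2\leq r\leq\sigma_1$. We use Proposition \ref{family}(ii), Taylor's formula for $h(\xi+\cdot)$, and \eqref{eq:large}. In the water, and wherever $h^\xi$ or $h(\xi+\cdot)$ is positive, they give
\begin{align*}
h^\xi-h(\xi+\cdot)=\sum_ig_i^K(\xi)\,\frac{J_i}h+O\big(|g^K(\xi)|\,|\xi|\,r^{-C_K}\big).
\end{align*}
Both $h^\xi$ and $h(\xi+\cdot)$ are $h+O(|\xi|r^{-C_K})$. Therefore, if $\nu$ is small enough,
\begin{align*}
w=\sum_ig_i^K(\xi)J_i+O\big(|g^K(\xi)|\,\sigma_1^2\big).
\end{align*}

Apply \eqref{eq:lower} to the span of the $J_i$. It shows that at the scale $\sigma_1$ the function $w$ satisfies \eqref{eq:persist}, and \eqref{eq:ratio} with $\lambda=\frac32$. By Lemma \ref{three} and Step 2, both properties pass from each scale to the next, down to a scale $\sigma$ comparable to $|\xi|^{4K}$. There \eqref{eq:w} and \eqref{eq:persist} give
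\begin{align*}
|\xi|^K\leq C\sigma^{1/2}|\log\sigma|^2\leq C|\xi|^{2K}\big|\log|\xi|\big|^2,
\end{align*}
which is false for small $\xi$.

Hence $g^K(\xi)=O(|\xi|^K)$ on $\Sigma$ for every $K$. Together with Step 1, this allows us to apply Lemma \ref{algebra}.
\end{proof}

\section{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
The singular points of rank at least two form a set that is flat in time at each of its points, by Lemma \ref{ranktwo}. Lemma \ref{rankone} covers the remaining singular points by countably many such sets. This proves the first assertion.

Let $E$ be one of these sets, and fix $K$. For an integer $j\geq1$, let $E_j$ consist of the points $(x_0,t_0)\in E$ such that
\begin{align*}
|t-t_0|\leq j|x-x_0|^K\quad\text{for all}\ (x,t)\in E\ \text{within distance}\ 1/j\ \text{of}\ (x_0,t_0).
\end{align*}
By \eqref{eq:flat}, $E=\bigcup_jE_j$. Divide $E_j$ into countably many pieces of diameter less than $1/j$.

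For small $\ell>0$, the spatial projection of one piece is covered by $C\ell^{-n}$ balls of radius $\ell$. Over each ball, the times of the piece lie in an interval of length $Cj\ell^K$. So the times of the piece form a set of Hausdorff dimension at most $n/K$.

Taking the countable union, the set of all singular times has dimension at most $n/K$. Since $K$ is arbitrary, its dimension is zero.
\end{proof}

\begin{thebibliography}{FRS2}
\bibitem[Bl]{Bl} A. Blanchet, \emph{On the singular set of the parabolic obstacle problem}, J. Differential Equations 231 (2006).
\bibitem[C77]{C77} L. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977).
\bibitem[C93]{C93} L. Caffarelli, \emph{A monotonicity formula for heat functions in disjoint domains}, in Boundary value problems for partial differential equations and applications, Masson, 1993.
\bibitem[C98]{C98} L. Caffarelli, \emph{The obst
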